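# Analytically one-dimensional planes and manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge2$ we construct a metric on $\mathbb R^n$, quasisymmetric to the Euclidean one, and a doubling measure supporting a $(1,1)$-Poincaré inequality, such that a single real-valued function is a global Cheeger chart. This answers a question of Kleiner and Schioppa, including the quasisymmetric version raised by David and Eriksson-Bique. We also prove that an Ahlfors $Q$-regular PI space homeomorphic to $\mathbb R^n$, $n\geq2$, can have analytic dimension one if and only if $n\ge3$ and $Q>n$.

## 1. Introduction

Write $\operatorname{Lip}f(x)=\limsup_{y\to x}|f(y)-f(x)|/d(x,y)$, and let $\operatorname{av}_B$ denote the $\mu$-average over $B$. A complete metric space with a doubling measure $\mu$ is a *$p$-PI space* if, for some $K$,
$$\operatorname{av}_B|f-\operatorname{av}_Bf|\le Kr\big(\operatorname{av}_{KB}(\operatorname{Lip}f)^p\big)^{1/p}$$
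for all Lipschitz $f$ and all balls $B$ of radius $r$. It is a *PI space* if this holds for some $p<\infty$. It is *Ahlfors $Q$-regular* if $\mu(B(x,r))\asymp r^Q$ for $0<r<\operatorname{diam}X$.

Cheeger [Ch] proved that a PI space is covered, up to a null set, by charts in which Lipschitz functions are differentiable almost everywhere. The largest dimension of a chart is the *analytic dimension*. We call a Lipschitz function $t:X\to\mathbb R$ a *global chart* if for every Lipschitz $f$ and almost every $x$ there is a unique number $Df(x)$ with
$$f(y)-f(x)=Df(x)\,(t(y)-t(x))+o(d(x,y)).$$
The analytic dimension is then one.

David's Lusin theorem [D] shows that, once the charts are given, differentials can be prescribed freely almost everywhere. A basic remaining problem is which differentiable structures exist, especially on manifolds. Call any pointed Gromov–Hausdorff limit of pointed rescalings of $X$ a *weak tangent*.

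**Question** (Kleiner–Schioppa [KS, Question 1.3]). Suppose a PI space and all its weak tangents are homeomorphic to $\mathbb R^n$, $n\ge2$. What can its analytic and Hausdorff dimensions be? In particular, can the analytic dimension be one for $n=3$, or even for $n=2$?

### Previous results

- Kleiner and Schioppa [KS] constructed PI spaces of analytic dimension one and arbitrary topological dimension. These are not manifolds.
- David and Kleiner [DK] proved that for $n=2$ the analytic dimension is at most two, and that two-dimensional charts are rectifiable.
- David and Eriksson-Bique [DE] obtained an analytically one-dimensional quasisymmetric plane *conditionally*, assuming that their "pillow space" is quasisymmetric to a Loewner space. They note that all known PI spaces quasisymmetric to $\mathbb R^n$ are infinitesimally Euclidean.
- Eriksson-Bique and Le Donne [EL] constructed Ahlfors regular PI manifolds of non-integer Hausdorff dimension for $n\ge3$. These have analytic dimension two.
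- Bonk and Kleiner [BK] proved that an Ahlfors $Q$-regular $Q$-Loewner $2$-sphere has $Q=2$. This covers Poincaré exponents $p\le Q$.

The survey [EM, Question 1.1] of October 2026 lists the existence of an analytically one-dimensional $\mathbb R^n$ as open, even for $n=2,3$ and without any condition on tangents.

### New results

**Theorem A.** *Let $n\ge2$ and $0<\alpha<1$. There are a metric $d$ and a measure $\mu$ on $\mathbb R^n$ such that $(\mathbb R^n,d,\mu)$ is a $1$-PI space with a global chart $t:\mathbb R^n\to\mathbb R$, and, for some $K$,*
$$\frac{d(x,y)}{d(x,z)}\le K\max\{s^{1-\alpha},s^{1+\alpha}\},\qquad s=\frac{|x-y|}{|x-z|}.$$

Thus $d$ is quasisymmetric to the Euclidean metric. By the standard compactness of quasisymmetric maps, all weak tangents are homeomorphic to $\mathbb R^n$.

**Theorem B.** *Let $n\ge2$. An Ahlfors $Q$-regular PI space homeomorphic to $\mathbb R^n$ and of analytic dimension one exists if and only if $n\ge3$ and $Q>n$. In that case it can be chosen to be $1$-PI, with Lebesgue measure as its measure, $x_1$ as a global chart, and all weak tangents homeomorphic to $\mathbb R^n$.*

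The planar obstruction holds for every analytic dimension and every Poincaré exponent.

**Theorem C.** *If a nonempty open subset of an Ahlfors $Q$-regular PI space embeds topologically in $\mathbb R^2$, then $Q\le2$.*

Taking products with Euclidean spaces (Remark 2.2), every analytic dimension $1,\dots,n$ occurs in the Question. By [DK] this list is complete for $n=2$. We do not decide whether analytic dimensions above $n$ occur when $n\ge3$.

By [Ch, St], Cheeger's Dirichlet form $\int(Df)^2d\mu$ on our spaces satisfies two-sided Gaussian heat kernel bounds. Under such bounds the martingale and analytic dimensions agree (see [EM]). Hence every $\mathbb R^n$ carries a diffusion of martingale dimension one with Gaussian bounds in a quasisymmetric metric.

### Method

For Theorem A we repeatedly corrugate a function $t$ and a divergence-free field $F$, keeping $F$ almost parallel to $\nabla t$. The metric has approximate density $|\nabla t|$, and the measure is a limit of the densities $F\cdot\nabla t$. The corrugations are thin sheets at $45^\circ$ to $\nabla t$, small in $L^1$ but large in $L^2$. They let us correct any gradient so that it aligns with $\nabla t$, and any vector field, without changing its divergence, so that it aligns with $F$. The first property prevents the metric from collapsing. The second gives a Poincaré inequality that involves only one derivative.

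The iteration follows the pattern of Nash [Na], and it uses the laminates and div–curl structure of homogenization theory. The examples in Theorem B adapt the idea of shortcuts at all scales from [La, KS], but identify no points.

## 2. A criterion

**Lemma 2.1.** *Let $(X,d,\mu)$ be complete and doubling, and let $t$ be Lipschitz with $\operatorname{Lip}t>0$ a.e. Suppose there is $K$ such that every Lipschitz $f$ admits a Borel function $g$ with $|g|\le K\operatorname{Lip}f$ a.e. and*
$$\inf_{b\in\mathbb R}\operatorname{av}_B|f-ct-b|\le Kr\operatorname{av}_{KB}|g-c|\tag{2.1}$$
*for all $c\in\mathbb R$ and all balls $B$ of radius $r$. Then $X$ is $1$-PI, $t$ is a global chart, and $Df=g$ a.e.*

*Proof.* Taking $c=0$ gives the Poincaré inequality. Let $x$ be a Lebesgue point of $g$ and put $u=f-g(x)t$. By (2.1) there are numbers $b_r$ with $\operatorname{av}_{B(x,r)}|u-b_r|=o(r)$.

Suppose $|u(y)-b_r|\ge\theta r$ at some $y\in B(x,r/2)$. Since $u$ is Lipschitz and $\mu$ is doubling, $|u-b_r|\ge\theta r/2$ on a proportion of $B(x,r)$ that is bounded below independently of $r$. This is impossible for small $r$. Hence $\sup_{B(x,r/2)}|u-b_r|=o(r)$, so $\operatorname{Lip}u(x)=0$. Uniqueness follows from $\operatorname{Lip}t(x)>0$. ∎

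**Remark 2.2.** The same proof works for vector-valued $t,g,c$, provided that almost everywhere $\operatorname{Lip}(c\cdot t)>0$ for all $c\ne0$. By Fubini's theorem and the Euclidean Poincaré inequality, the hypothesis passes to $X\times\mathbb R^{k-1}$, with chart $(t(x),y)$ and with $g$ the vector of partial derivatives.

## 3. Proof of Theorem A

In this section $C$, and the constant in $O(\cdot)$, depend only on $n$. We first choose $\eta>0$ small in terms of $n$. Constants $L$ depend only on $n$ and $\eta$. We choose $\varepsilon>0$ last, so small that $L\varepsilon\le\eta$ and $L\le\varepsilon^{-\alpha}$ for each of the finitely many constants $L$ below. Balls $B(x,r)$ are Euclidean.

### 3.1. The profile

Let $S$ be the unit sphere of $\mathbb C^N$, where $N=2^n$, and let $J$ be multiplication by $\sqrt{-1}$. For a function $h$ on $S$ put
$$\langle h\rangle(Z)=\frac1{2\pi}\int_0^{2\pi}h(e^{\theta J}Z)\,d\theta,\qquad Ih(Z)=\frac1{2\pi}\int_0^{2\pi}\theta\, h(e^{\theta J}Z)\,d\theta .$$
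Integration by parts shows that the derivative of $Ih$ in the direction $JZ$ is $h-\langle h\rangle$.

Fix an index $i\in\{2,\dots,n\}$. Let $\mathcal A=\{a\in\mathbb R^n:a_1=0,\ |a|\le1/2\}$, and for $a\in\mathcal A$ put $q=(1+a_i)/(1-a_i)$.

**Lemma 3.1.** *There is a smooth $p:\mathcal A\times S\to(0,\infty)$ such that*
$$\langle p\rangle=1,\qquad b:=\langle 1/p\rangle=\max(q,1)+O(\eta),\qquad \langle p^2\rangle,\ \langle p^{-2}\rangle\ge\frac1{C\eta}.$$

*Proof.* On every circle orbit, $H(Z)=\operatorname{Re}\sum_{\sigma=1}^N (Z_\sigma)^\sigma$ is a nonzero trigonometric polynomial of mean zero. It therefore takes both signs and has finitely many zeros. By compactness there is $\delta>0$ such that, on every orbit, $H$ takes all values in $[-\delta,\delta]$ and $\{|H|\le\delta\}$ has relative measure at most $\eta^3$.

Take a nonzero smooth $\chi\ge0$ supported in $(0,\delta)$, and set $s_\pm=\chi(\pm H)/\langle\chi(\pm H)\rangle$. These two functions have disjoint supports and mean one. By Cauchy–Schwarz, $\langle s_\pm^2\rangle\ge\eta^{-3}$.

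Choose a smooth $\kappa(a)$ with $\eta\le\kappa-\max(q-1,0)\le2\eta$, and put
$$p_0=\frac{1+\eta s_+}{1+\kappa s_-}.$$
Then $\langle p_0\rangle=1+\eta+O(\eta^3)$ and $\langle1/p_0\rangle=1+\kappa+O(\eta^3)$. Also $p_0\ge\eta s_+$ and $1/p_0\ge\eta s_-$. Take $p=p_0/\langle p_0\rangle$. ∎

### 3.2. The model corrugation

All objects in this subsection are smooth functions on $\mathcal A\times S$. Put
$$\tau=\frac{e_1+e_i}2,\qquad \nu=\frac{e_1-e_i}2,\qquad w=\sqrt{\frac{1+p^2}2}.$$
Define an orthonormal frame by
$$\hat e_1=\frac{\tau+p\nu}w,\qquad \hat e_i=\frac{\nu-p\tau}w,\qquad \hat e_k=e_k\quad(k\ne1,i).$$

**Gradients.** Set
$$\xi_1=w\hat e_1,\qquad \xi_i=w\hat e_1-\frac{2w^2}{\langle w^2\rangle}\nu,\qquad \xi_k=e_k\quad(k\ne1,i).$$
Since $e_1=\tau+\nu$ and $e_i=\tau-\nu$, we have
$$\langle\xi_k\rangle=e_k,\qquad \xi_k-e_k\in\mathbb R\nu,\qquad \frac{\xi_i\cdot\hat e_i}{w}=-\frac1{\langle w^2\rangle}=O(\eta).\tag{3.1}$$

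**Fluxes.** Let $a^\perp=a-a_ie_i$ and set
$$\Phi_1=\frac{1+a_i}{bp}\,\tau+(1-a_i)\nu+a^\perp .$$
Then $\Phi_1=z\big(\hat e_1+\sum_{k\ge2}\hat a_k\hat e_k\big)$, where
$$z=\frac1{2w}\Big(\frac{1+a_i}{bp}+(1-a_i)p\Big),\qquad \hat a_i=\frac{(1-a_i)(b-q)}{2bwz},\qquad \hat a_k=\frac{a_k}z\quad(k\ne1,i).$$
We have $w\ge1/\sqrt2$ and $z\ge(1+1/p)/C$. Writing $a_i^-=\max(-a_i,0)$, Lemma 3.1 gives
$$\langle z^2\rangle\ge\frac1{C\eta},\qquad -C\eta\le\hat a_i\le C(a_i^-+\eta),\qquad |\hat a_k|\le C|a_k|\quad(k\neq1,i).\tag{3.2}$$

Set $\Phi_k=e_k$ for $k\ne1,i$, and
$$\Phi_i=\gamma\Phi_1-\frac z{\langle z^2\rangle}\hat e_i-\langle\gamma\rangle a^\perp,\qquad \gamma=\frac1{1-a_i}\Big(\frac z{w\langle z^2\rangle}-1\Big).\tag{3.3}$$
Here $|\langle\gamma\rangle|\le C$, because $z/w\le Cz^2$. Expanding (3.3) gives
$$\Phi_i=\frac1{1-a_i}\Big(\frac{2z^2}{\langle z^2\rangle}-\frac{1+a_i}{bp}\Big)\tau-\nu+(\gamma-\langle\gamma\rangle)a^\perp .$$
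The coefficient of $\tau$ has mean one. Therefore
$$\langle\Phi_1\rangle=e_1+a,\qquad \langle\Phi_k\rangle=e_k\quad(k\ge2),\qquad \Phi_k-\langle\Phi_k\rangle\perp\nu\quad(k\ge1).\tag{3.4}$$

### 3.3. One step

A *state at scale $\ell$* consists of a smooth function $t$, a smooth divergence-free field $F$, and a smooth map $E:\mathbb R^n\to O(n)$, such that
$$\nabla t=\rho Ee_1,\qquad F=\varphi E(e_1+a),\qquad \rho,\varphi>0,\quad a(x)\in\mathcal A,$$
and
$$|\nabla\log\rho|+|\nabla\log\varphi|+|\nabla E|+|\nabla a|\le\varepsilon/\ell .\tag{3.5}$$
A state determines two bases at each point:
$$X_k=\rho Ee_k\quad(k\ge1);\qquad Y_1=F,\quad Y_k=\varphi Ee_k\quad(k\ge2).$$

The divergence of a matrix field is taken row by row. If $\Omega$ is antisymmetric, then $\operatorname{div}\Omega$ is divergence-free. Fix a radial mollifier $\vartheta$ supported in the unit ball. At scale $\ell$, a bar denotes convolution with $\vartheta_\ell=\ell^{-n}\vartheta(\cdot/\ell)$.

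**Lemma 3.2.** *Take a state at scale $\ell$ with $|a|\le\sqrt\eta$, and an index $i\ge2$. There are smooth functions $\psi_k$, smooth antisymmetric matrix fields $\Omega_k$ $(1\le k\le n)$, and a state $(t',F',E')$ at scale $\varepsilon^3\ell$ with*
$$t'=t+\psi_1,\qquad F'=F+\operatorname{div}\Omega_1,$$
*such that the following hold.*

**(a)** *The ratios $\rho'/\rho$ and $\varphi'/\varphi$ lie in $[1/L,L]$. For $m=0,1,2$,*
$$|\nabla^m\psi_k|\le L\rho(\varepsilon\ell)^{1-m},\qquad |\nabla^m\Omega_k|\le L\varphi(\varepsilon\ell)^{1-m}.$$

**(b)** *$|a_k'|\le C(|a_k|+\eta)$ for all $k$, and $-C\eta\le a_i'\le C(a_i^-+\eta)$.*

**(c)** *Let $M$ be either of the matrix fields defined by*
$$X_k+\nabla\psi_k=\sum_lM_{lk}X'_l\qquad\text{or}\qquad Y_k+\operatorname{div}\Omega_k=\sum_lM_{lk}Y'_l .$$
*Then $Me_1=e_1$, $|M|\le L$ and $|\nabla M|\le L/(\varepsilon\ell)$. The block $(M_{lk})_{l,k\ge2}$ equals $\Delta+O(\sqrt\eta)$, where $\Delta(x)$ is diagonal, $|\Delta|\le C$, and $\Delta_{ii}=0$.*

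*Proof.* Let $\omega=\nu/|\nu|$. We need oscillations in the direction $E\omega$, which need not be a gradient, so we use a sphere-valued phase.

Choose $\chi\in C_c^\infty((-1,1)^n)$ with $\sum_{y\in\mathbb Z^n}\chi(x-y)^2=1$. Index the coordinates of $\mathbb C^N$ by the classes $\sigma\in\mathbb Z^n/2\mathbb Z^n$, and set
$$Z_\sigma(x)=\sum_{y\in\sigma}\chi(x/\ell-y)\exp\Big(\sqrt{-1}\,\frac{(E(\ell y)\omega)\cdot x}{\varepsilon\ell}\Big).$$
Terms in the same class have disjoint supports, so $Z(x)\in S$. By (3.5), for unit vectors $e$,
$$\varepsilon\ell\,\partial_eZ=(E\omega\cdot e)JZ+O(\varepsilon),\qquad |\nabla^2Z|\le C(\varepsilon\ell)^{-2}.$$

Let $P_k=I(\xi_k-e_k)$ and $R_k=I(\Phi_k-\langle\Phi_k\rangle)$. From now on evaluate all model quantities at $(\bar a(x),Z(x))$. Define
$$\psi_k=\varepsilon\ell\,\bar\rho\;\omega\cdot P_k,\qquad \Omega_k=\varepsilon\ell\,\bar\varphi\,\bar E\,(R_k\omega^T-\omega R_k^T)\bar E^T .$$
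By (3.5), mollification changes $E$ and $a$ by $O(\varepsilon)$, and changes $\rho$ and $\varphi$ by a factor $1+O(\varepsilon)$. The derivatives of order $m=1,2$ of the mollified quantities are $O(\varepsilon\ell^{-m})$, multiplied by $\rho$ or $\varphi$ where appropriate. This proves the bounds on $\psi_k$ and $\Omega_k$.

The leading terms of their first derivatives come from differentiating $Z$. Using (3.1) and (3.4), we get
$$X_k+\nabla\psi_k=\rho\,(E\xi_k+O(L\varepsilon)),\qquad Y_k+\operatorname{div}\Omega_k=\varphi\,(E\Phi_k+O(L\varepsilon)).\tag{3.6}$$

Obtain $E'$ by applying Gram–Schmidt to $\nabla t',E\hat e_2,\dots,E\hat e_n$. By (3.6),
$$E'e_k=E\hat e_k+O(L\varepsilon),\quad \rho'/\rho=w+O(L\varepsilon),\quad \varphi'/\varphi=z+O(L\varepsilon),\quad a'_k=\hat a_k+O(L\varepsilon).$$
This completes (a). Together with (3.2) it gives (b), and in particular $|a'|\le1/2$.

The quantities $E'$, $\log(\rho'/\rho)$, $\log(\varphi'/\varphi)$, $a'$ and $M$ are smooth functions of $E$, $a$, $\hat e_k$, $\nabla\psi_k/\rho$ and $\operatorname{div}\Omega_k/\varphi$. These arguments are bounded by $L$, and all denominators are at least $1/L$. Hence their gradients are at most $L/(\varepsilon\ell)$. Since $L\varepsilon\le\eta$, this gives (3.5) at scale $\varepsilon^3\ell$.

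The identity $Me_1=e_1$ holds exactly, by the definition of $t'$ and $F'$. Up to $O(L\varepsilon)$, the columns of $M$ are the coordinates of the $\xi_k$ in the basis $(w\hat e_1,\dots,w\hat e_n)$, or of the $\Phi_k$ in the basis $(\Phi_1,z\hat e_2,\dots,z\hat e_n)$. For $k\ne1,i$ the only nonzero coordinate is the diagonal one, $1/w$ or $1/z$. For $k=i$, all coordinates except the first are $O(\eta+|\bar a|)$, by (3.1)–(3.3). This proves (c). ∎

### 3.4. Iteration and alignment

Put $\ell_j=\varepsilon^{3j}$ for $j\in\mathbb Z$. For $j\le0$ take the state $t_j=x_1$, $F_j=e_1$, $E_j=\mathrm{Id}$. Starting at $j=0$, apply Lemma 3.2 with the indices
$$2,2,3,3,\dots,n,n$$
repeated periodically.

By (b), the first step with index $i$ gives $a_i\ge-C\eta$, and the second then gives $|a_i|\le C\eta$. At most $2n-2$ steps pass before this happens again. So (b) gives $|a|\le C\eta\le\sqrt\eta$ at every stage, and the iteration continues forever.

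From now on, the constants in $\lesssim$ and $\asymp$ may depend on $n,\eta,\varepsilon$. Put
$$r_j=\rho_j\ell_j,\qquad m_j=\rho_j\varphi_j=F_j\cdot\nabla t_j .$$
Then
$$\varepsilon^3/L\le r_{j+1}/r_j\le L\varepsilon^3\le1/2 .\tag{3.7}$$
By (3.5), each of $\rho_j,\varphi_j,r_j,m_j$ takes comparable values at points within distance $\lesssim\ell_j$ of each other.

**Lemma 3.3 (alignment).** *Let $j\in\mathbb Z$.*

**(i)** *Let $u$ be smooth, and suppose the coordinate vector $U$ of $\nabla u$ in the basis $X$ of state $j$ satisfies $|U|+\ell_j|\nabla U|\le1$. Then there are smooth $u_l$, $l\ge j$, with $u_j=u$ and*
$$|\nabla u_l|\lesssim\rho_l,\qquad |u_{l+1}-u_l|\lesssim r_l .$$
*They equal $u$ outside the $2\ell_j$-neighbourhood of $\operatorname{supp}\nabla u$.*

**(ii)** *Let $G$ be a smooth field whose coordinate vector $U$ in the basis $Y$ of state $j$ satisfies the same bound. Then there are smooth $G_l$, $l\geq j$, with*
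$$\operatorname{div}G_l=\operatorname{div}G,\qquad \sup\frac{|G_l-\beta_lF_l|}{\varphi_l}\to0 .$$
*Here the $\beta_l$ are continuous and converge uniformly to a function $\beta$ with $|\beta|\lesssim1$. Both $G_l$ and $\beta_l$ are supported in the $2\ell_j$-neighbourhood of $\operatorname{supp}G$.*

*Proof.* If $j<0$, leave the object unchanged until stage $0$. At each stage $l\geq\max(j,0)$, with $\ell=\ell_l$ and current coordinate vector $U$, put
$$u'=u+\sum_k\bar U_k\psi_k,\qquad\text{respectively}\qquad G'=G+\operatorname{div}\sum_k\bar U_k\Omega_k .$$
This preserves $\operatorname{div}G$ and enlarges the relevant supports by at most $\ell$. In the first case,
$$\nabla u'=\sum_k\bar U_k(X_k+\nabla\psi_k)+\sum_k(U_k-\bar U_k)X_k+\sum_k\psi_k\nabla\bar U_k .$$
The same identity holds for $G'$, with $Y_k,\operatorname{div}\Omega_k,\Omega_k$ in place of $X_k,\nabla\psi_k,\psi_k$.

Write $U=(\beta,v)\in\mathbb R\times\mathbb R^{n-1}$, and set
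$$V=\|v\|_\infty,\qquad W=\ell\|\nabla U\|_\infty,\qquad \Sigma=V+W/\varepsilon .$$
We have $|U-\bar U|+\ell|\nabla\bar U|+\ell^2|\nabla^2\bar U|\le CW$. So in both cases the estimates in Lemma 3.2 and its proof give
$$U'=M\bar U+\mathcal R,\qquad |\mathcal R|\le LW,\qquad |\nabla \mathcal R|\le LW/(\varepsilon\ell).$$
Since $Me_1=e_1$ exactly, the term $(\nabla M)\bar U$ involves only $\bar v$. Consequently
$$W'\le L\varepsilon^2(V+W),\qquad U'=MU+O(LW).$$
Using Lemma 3.2(c) and $L\varepsilon\le\eta$, we obtain
$$v'(x)=\Delta(x)v(x)+O(\sqrt\eta\,\Sigma),\qquad W'/\varepsilon\le\eta\Sigma,\qquad |\beta'-\beta|\le L\Sigma .\tag{3.8}$$

In particular $\Sigma_{l+1}\le C\Sigma_l$. Any $2n-2$ consecutive matrices $\Delta(x)$ have product zero, since they are diagonal and each diagonal position vanishes in one of them. Iterating (3.8) therefore gives
$$\Sigma_{l+2n-2}\le C\sqrt\eta\,\Sigma_l\le\Sigma_l/2 .$$
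Thus $v_l\to0$ geometrically, and $\beta_l$ converges uniformly with $|\beta_l|\lesssim1$. This proves (ii) and the gradient bound in (i). The bound on $u_{l+1}-u_l$ follows from Lemma 3.2(a). ∎

### 3.5. The measure

Let $\mu_l=m_l\,dx$. With $\psi_1,\Omega_1$ taken from step $l$,
$$m_{l+1}-m_l=\operatorname{div}\big(\psi_1F_{l+1}+\Omega_1^T\nabla t_l\big).$$
Hence, for Lipschitz test functions $\zeta$,
$$\Big|\int\zeta\,d\mu_{l+1}-\int\zeta\,d\mu_l\Big|\le L\varepsilon\ell_l\int|\nabla\zeta|\,d\mu_l .\tag{3.9}$$

All fields are bounded at each finite stage, so we may take $\zeta(y)=e^{-|y-x|/\ell_j}$. Then $|\nabla\zeta|\le\zeta/\ell_j$. Iterating (3.9) and using (3.5), we get
$$\int\zeta\,d\mu_l\le2\int\zeta\,d\mu_j\le Cm_j(x)\ell_j^n\qquad(l\ge j).$$
The $\mu_l$ thus have locally bounded masses, and by (3.9) they converge weakly to a Radon measure $\mu$.

Next take $\zeta(y)=\max(1-|y-x|/\ell_j,0)$. Its $\mu_j$-integral is at least $m_j(x)\ell_j^n/C$. By (3.9) and the mass bound, all later steps together change this integral by at most $CL\varepsilon\, m_j(x)\ell_j^n$. Therefore
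$$\mu(B(x,\ell_j))\asymp m_j(x)\ell_j^n\qquad(x\in\mathbb R^n,\ j\in\mathbb Z).\tag{3.10}$$
Since $m_{j+1}\asymp m_j$, the measure $\mu$ is doubling for the Euclidean metric.

### 3.6. The metric

Put $\delta(x,y)=r_l(x)$ when $\ell_{l+1}<|x-y|\le\ell_l$. Define
$$d(x,y)=\sup\big\{|u(x)-u(y)|:\ |u(x')-u(y')|\le\delta(x',y')\text{ for all }x'\ne y'\big\}.$$
This is a pseudometric with $d\le\delta$. We claim that $d\gtrsim\delta$.

Given $x\ne y$, let $j$ be least with $\ell_j\le|x-y|/10$. Take a standard bump $u$ equal to $r_j(x)$ on $B(x,3\ell_j)$ and supported in $B(x,4\ell_j)$. Up to a constant factor, Lemma 3.3(i) applies. It yields a limit $u_\infty$, supported in $\overline B(x,6\ell_j)$, with
$$u_\infty(x)=r_j(x),\qquad u_\infty(y)=0,\qquad |u_\infty-u_l|\lesssim r_l\quad(l\geq j).$$

Suppose $\ell_{l+1}<|x'-y'|\le\ell_l$.

- If $l\ge j$, comparison with $u_l$ gives $|u_\infty(x')-u_\infty(y')|\lesssim r_l(x')$.
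- If $l<j$, the difference vanishes unless one of the two points lies in the support. In that case it is $\lesssim r_j(x)\le r_l(x)\asymp r_l(x')$.

So a fixed multiple of $u_\infty$ is admissible in the definition of $d$, and $d(x,y)\gtrsim r_j(x)\asymp\delta(x,y)$.

Thus $d\asymp\delta$. By (3.7) and $L\le\varepsilon^{-\alpha}$, the quasisymmetry estimate of Theorem A holds. In particular $d$ induces the Euclidean topology, is complete, and makes $\mu$ doubling. If $r\asymp r_j(x)$, then $B_d(x,r)$ lies between two Euclidean balls about $x$ with radii comparable to $\ell_j$.

The limit $t=\lim t_j$ satisfies $|t-t_j|\le2L\varepsilon r_j$. Comparison with $t_j$ shows that $t$ is $d$-Lipschitz. For $y=x+\ell_jE_j(x)e_1$, the same comparison and (3.5) give $t(y)-t(x)\ge r_j(x)/2$. Hence $\operatorname{Lip}t\asymp1$ everywhere.

### 3.7. The derivative and the Poincaré inequality

Let $f$ be $d$-Lipschitz. Put
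$$f_l=f*\vartheta_{\ell_l},\qquad g_l=\frac{F_l\cdot\nabla f_l}{m_l},\qquad N_l(x)=\sup_{|y-x|\le2\ell_l}\frac{|f(y)-f(x)|}{r_l(x)}.$$
The $N_l$ are uniformly bounded, and $\limsup_l N_l\lesssim\operatorname{Lip}f$. Moreover $|\nabla f_l(x)|\lesssim\rho_l(x)N_l(x')$ whenever $|x-x'|\le\ell_l$. By (3.10),
$$|g_l(x)|\,m_l(x)\lesssim\ell_l^{-n}\int_{B(x,\ell_l)}N_l\,d\mu .$$
Pass to a subsequence along which $g_l\mu_l$ converges weakly. By Fubini's theorem and the reverse Fatou lemma, the limit has the form $g\mu$ with $|g|\lesssim\operatorname{Lip}f$ a.e.

Fix $c\in\mathbb R$ and put $\tilde f=f-ct$. Let $G$ be a smooth field supported in $B(y,2\ell_j)$, with $|G|+\ell_j|\nabla G|\lesssim\ell_j^{1-n}$. Apply Lemma 3.3(ii) after scaling by a constant, so that $|\beta|\lesssim\ell_j^{1-n}/\varphi_j(y)$.

We have $f_l-ct_l\to\tilde f$ locally uniformly. The ratios $|\nabla(f_l-ct_l)|/\rho_l$ are uniformly bounded, and the measures $\rho_l\varphi_l\,dx$ have locally bounded masses. Hence, along the subsequence,
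$$-\int\tilde f\operatorname{div}G\,dx=\lim_l\int G_l\cdot\nabla(f_l-ct_l)\,dx=\lim_l\int\beta_l(g_l-c)\,d\mu_l=\int\beta(g-c)\,d\mu .$$
By (3.10),
$$\Big|\int\tilde f\operatorname{div}G\,dx\Big|\lesssim r_j(y)\operatorname{av}_{B(y,4\ell_j)}|g-c| .\tag{3.11}$$

For $|x-y|<\ell_j$, both
$$\vartheta_{\ell_j}(\cdot-y)-\vartheta_{\ell_j}(\cdot-x)\qquad\text{and}\qquad\vartheta_{\ell_j}(\cdot-y)-\vartheta_{\ell_{j+1}}(\cdot-y)$$
are divergences of such fields $G$. For the first, integrate along the translation from $y$ to $x$. For the second, integrate the identity $\partial_s\vartheta_s(\xi)=-\operatorname{div}(\xi\,\vartheta_s(\xi)/s)$.

Telescoping, and using (3.7) and (3.11), we find that for $y\in B(x,\ell_j)$,
$$|\tilde f(y)-\tilde f*\vartheta_{\ell_j}(x)|\lesssim r_j(x)\sum_{l\ge j}2^{j-l}\operatorname{av}_{B(y,4\ell_l)}|g-c| .$$
Integrate in $y$ with respect to $\mu$. By doubling and Fubini's theorem,
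$$\int_{B(x,\ell_j)}|\tilde f-\tilde f*\vartheta_{\ell_j}(x)|\,d\mu\lesssim r_j(x)\int_{B(x,5\ell_j)}|g-c|\,d\mu .$$
By the comparison of balls in §3.6, this gives (2.1). Lemma 2.1 completes the proof of Theorem A. ∎

## 4. The Ahlfors regular examples

Fix $n\ge3$ and $Q>n$. In this section the measure is Lebesgue measure. The constants $C$, a small $\delta$, and a large $T$ depend only on $n$. We choose an integer $A$, large in terms of $n$ and $Q$, and put
$$\lambda=A^2,\qquad \Lambda=\lambda^{(Q-1)/(n-1)}.$$
Both $A/\lambda$ and $\lambda/\Lambda$ are then as small as we wish.

### 4.1. Boxes of varying shape

Given continuous maps $h^j:\mathbb R^n\to(0,\infty)^n$, define the open boxes
$$R_j(x,s)=\{y:|y_k-x_k|<s\,h^j_k(x)\text{ for all }k\}.$$

**Lemma 4.1.** *There are such maps $h^j$, $j\in\mathbb Z$, with the following properties.*

1. *$h_1^j=\lambda^{-j}$, $\ \prod_kh_k^j=\lambda^{-jQ}$, and $\Lambda^{-2}\le h^{j+1}_k/h_k^j\le1/A$.*
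2. *$1/2\le h_k^j(y)/h_k^j(x)\le2$ for $y\in R_j(x,100T)$.*
3. *If $x^{l+1}\in R_{j+1}(x^l,2)$ for $0\le l<\lambda$, then $|x_k^\lambda-x_k^0|\le h_k^j(x^0)/2$ for $k\ge2$.*
4. *For every $x$ and $k\ge2$ there is $x'=x+se_1$, with $|s|\le T\lambda^{-j}$, such that $h_k^{j+1}=h_k^j/A$ on $R_j(x',\delta)$.*

*Proof.* Start at some level with a constant map satisfying the two equalities in (1). We construct smooth maps at all later levels, maintaining
$$|\partial_v\log h^j_k|\le\frac1{1000T}\max_l\frac{|v_l|}{h_l^j}.\tag{4.1}$$
Integrating (4.1) along segments gives (2).

*Placing the shortcuts.* Given $h=h^j$, define the needle
$$\mathcal N(z)=\{y:|y_1-z_1|<T\lambda^{-j}/4,\ \ |y_l-z_l|<\delta h_l(z)/8\text{ for }l\ge2\}.$$
Choose a maximal family of points $z$, each assigned a type in $\{2,\dots,n\}$, such that the boxes $R_j(z,1)$ are disjoint and needles of the same type are disjoint. We claim that for every $x$ and $k\geq2$ there is a point $z$ of type $k$ with
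$$|z_1-x_1|\le T\lambda^{-j},\qquad |z_l-x_l|<\delta h_l(z)\quad(l\ge2).\tag{4.2}$$

Suppose not, and consider the candidates $x'=x+se_1$ with $|s|\le T\lambda^{-j}/2$. By (2), no $\mathcal N(x')$ meets a needle of type $k$.

If $R_j(z,1)$ meets some $R_j(x',1)$, then $\mathcal N(z)$ lies in the box about $x$ with half-widths $T\lambda^{-j}$ and $Ch_l(x)$, $l\geq2$. Comparing volumes for each type, there are at most $C\delta^{1-n}$ such points $z$, with $C$ independent of $T$. Each rules out an interval of values of $s$ of length at most $4\lambda^{-j}$. If $T$ is large in terms of $\delta$, some candidate can be added with type $k$. This contradicts maximality.

*The next level.* Take a smooth $\chi:\mathbb R^n\to[0,1]$ that equals $1$ on $[-4\delta,4\delta]^n$ and is supported in $(-5\delta,5\delta)^n$. Put
$$b_k(y)=\sum_{z\text{ of type }k}\chi\Big(\frac{y_1-z_1}{h_1(z)},\dots,\frac{y_n-z_n}{h_n(z)}\Big),\qquad b_{n+1}=b_2,$$
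$$h_1^{j+1}=h_1/\lambda,\qquad h_k^{j+1}=\Lambda^{-1}(\Lambda/A)^{b_k-b_{k+1}}h_k\quad(k\ge2).$$
The exponents sum to zero, and (1) follows. Since $n\ge3$, the functions $b_k$ and $b_{k+1}$ have disjoint supports. So (4) follows from (4.2) on taking $x'_1=z_1$. Also
$$|\partial_v\log h_k^{j+1}|\le C\log\Lambda\,\max_l\frac{|v_l|}{h_l}\le\frac{C\log\Lambda}A\max_l\frac{|v_l|}{h_l^{j+1}},$$
which gives (4.1) at level $j+1$ for large $A$.

*Proof of (3).* Follow the chain while it remains in $R_j(x^0,3)$. By volume, at most $C$ of the boxes $R_j(z,1)$ meet this box, with $C$ independent of $\delta$.

A step starting outside the support of $b_k$ changes the $k$-th coordinate by at most $4h_k(x^0)/\Lambda$. When the chain enters the support of a bump of type $k$, skip to the point following its last visit to that support. The net change over this stretch is at most $C(\delta+1/A)h_k(x^0)$, and each bump is used at most once in this way.

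For small $\delta$ and large $A$, the total change is therefore at most
$$\big(4\lambda/\Lambda+C\delta+C/A\big)h_k(x^0)\le h_k(x^0)/2 .$$
The first coordinate changes by less than $2\lambda^{-j}$. By induction the chain never leaves $R_j(x^0,3)$, and (3) holds.

*All scales.* Start the construction at level $-J$. Apply a volume-preserving diagonal map fixing $x_1$, so that $h^0(0)=(1,\dots,1)$. By (1), any given compact set lies in $R_j(0,1)$ once $j$ is sufficiently negative. So by (1) and (2), each $h^j$ is bounded above and below on compact sets, uniformly for large $J$. By (4.1), a subsequence converges locally uniformly as $J\to\infty$. Since the boxes are open, (1)–(4) pass to the limit. ∎

### 4.2. The metric

Call a pair $x,y$ a *$j$-step* if $y\in R_j(x,1)$ or $x\in R_j(y,1)$. Let $d_j(x,y)$ be $\lambda^{-j}$ times the least number of $j$-steps joining $x$ to $y$.

By (1)–(3), the endpoints of $\lambda$ consecutive $(j+1)$-steps form a $j$-step. By induction, so do the endpoints of $\lambda^{l-j}$ consecutive $l$-steps. Hence $d_j\le d_l+\lambda^{-j}$ for $l>j$, and $d=\lim_{l\to\infty} d_l$ exists in $[0,\infty]$. It is symmetric and satisfies the triangle inequality. Moreover
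$$d(x,y)\ge|x_1-y_1|,\qquad d(x,x+se_1)=|s|,\qquad B_d(x,\lambda^{-j})\subset R_j(x,2).\tag{4.3}$$

For an upper bound, put
$$D_{j,l}=\sup\{\lambda^jd_l(x,y):x\in\mathbb R^n,\ y\in R_j(x,1)\},$$
so that $D_{l,l}\le1$. Let $j<l$. Join $x$ to $y\in R_j(x,1)$ by at most $C$ coordinate segments, where a segment in direction $e_k$ has length at most $\delta h_k^j(x)/8$.

To traverse a segment with $k\ge2$, move in direction $e_1$ to the box given by (4). Traverse the translated segment there in $A$ steps of level $j+1$, and then move back. This gives
$$D_{j,l}\le C+(CA/\lambda)D_{j+1,l}.$$
Since $CA/\lambda\le1/2$, the numbers $D_{j,l}$ are bounded. Thus
$$R_j(x,1)\subset B_d(x,C\lambda^{-j}).\tag{4.4}$$
By (1), (4.3) and (4.4), $d$ is a proper metric inducing the Euclidean topology, and Lebesgue measure is Ahlfors $Q$-regular.

Now consider any pointed rescaling. After a diagonal affine change of coordinates, it is a multiple, by a factor in $[1,\lambda]$, of a metric built from maps satisfying (1)–(4), with base point $0$ and $h^0(0)=(1,\dots,1)$.

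The local bounds at the end of the proof of Lemma 4.1 apply to all such maps. By (4.3) and (4.4), the resulting metrics are equicontinuous on compact sets, uniformly positive on compact sets off the diagonal, and uniformly proper. So any sequence of them has a subsequence converging locally uniformly to a proper metric that induces the Euclidean topology. Hence every weak tangent is homeomorphic to $\mathbb R^n$.

### 4.3. The Poincaré inequality

Let $u$ be $d$-Lipschitz. By (4.3), $\partial_1u$ exists a.e. and $|\partial_1u|\le\operatorname{Lip}u$. Put $O_j(x)=\inf_b\operatorname{av}_{R_j(x,1)}|u-b|$. We claim that
$$O_j(x)\le C\operatorname{av}_{R_j(x,2T)}\big(\lambda^{-j}|\partial_1u|+A\,O_{j+1}\big).\tag{4.5}$$

Changing one coordinate at a time and subdividing increments gives
$$O_j(x)\le C\max_k\ \sup_{|s|\le\delta h^j_k(x)/8}\ \operatorname{av}_{R_j(x,1)}|u(\cdot+se_k)-u| .$$
The term $k=1$ is bounded by the first term of (4.5).

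For $k\ge2$, cover $R_j(x,1)$ by $C$ boxes $P$ centred in it, with half-widths $\delta h_l^j(x)/8$. Apply (4) at the centre of $P$, and slide both $P$ and $P+se_k$ in direction $e_1$ into the resulting box. Sliding changes $\int_P|u(\cdot+se_k)-u|$ by at most
$$2T\lambda^{-j}\int_{R_j(x,2T)}|\partial_1u| .$$

Let $P'$ be the translate of $P$, let $P''$ be the convex hull of $P'$ and $P'+se_k$, and put $v=se_k/A$. Then
$$\int_{P'}|u(\cdot+se_k)-u|\le A\int_{P''}|u(\cdot+v)-u| .$$
On $P''$ we have $|v|\le h_k^{j+1}/4$. So if $y\in P''$ and $z\in R_{j+1}(y,1/4)$, both $y$ and $y+v$ lie in $R_{j+1}(z,1)$. Averaging over $z$ and applying Fubini's theorem,
$$\int_{P''}|u(\cdot+v)-u|\le2\cdot4^n\int_{R_j(x,2T)}O_{j+1}.$$
This proves (4.5).

For a bounded open set $U$ put $U'=\bigcup_{x\in U}R_j(x,2T)$. Integrating (4.5) and using (1) and (2),
$$\int_UO_j\le C\lambda^{-j}\int_{U'}|\partial_1u|+CA\int_{U'}O_{j+1}.$$
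Insert this repeatedly into (4.5), at levels $j+1,j+2,\dots$. All the sets involved stay in $B_d(x,K\lambda^{-j})$ for some $K=K(n,Q)$. The resulting series converges because $CA/\lambda\le1/2$. The remainder tends to zero for the same reason, since by (4.4) $O_l$ is at most $C\lambda^{-l}$ times the Lipschitz constant of $u$. Increasing $K$, we obtain
$$O_j(x)\le K\lambda^{-j}\operatorname{av}_{B_d(x,K\lambda^{-j})}|\partial_1u| .$$

Applied to $u=f-cx_1$, and combined with (4.3), this gives (2.1) with $t=x_1$ and $g=\partial_1f$. Lemma 2.1 proves the existence part of Theorem B. ∎

## 5. Obstructions

### 5.1. Proof of Theorem C

Suppose $Q>2$. PI spaces are proper and quasiconvex [Ch, Theorem 17.1], so after a bi-Lipschitz change we may assume that $X$ is geodesic. We may also assume that the Poincaré exponent satisfies $p>1$. Fix a closed ball inside the planar open set.

**A measure on curves.** The nonconstant rectifiable curves in this ball have positive $p$-modulus. Otherwise zero would be a $p$-weak upper gradient there of every function. That contradicts the upper-gradient form of the Poincaré inequality, which is equivalent to ours [Ke].

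By the duality theorem of [ADS], a Borel family of positive $p$-modulus carries a probability measure $P$ whose averaged arclength measure has a density in $L^{p/(p-1)}(\mu)$. Parametrize the curves by arclength, let $\Pi=ds\,dP(\gamma)$, and put $e(\gamma,s)=\gamma(s)$. Then $e_\#\Pi=f\mu$ with $f\in L^1(\mu)$.

By metric differentiability [Ki], for $\Pi$-almost every $(\gamma,s)$,
$$d(\gamma(s+a),\gamma(s+b))=|a-b|+o(|a|+|b|).$$
So there are $r_0>0$ and a set $G$ with $\Pi(G)>0$ such that, for $(\gamma,s)\in G$, the curve is defined on $[s,s+11r_0]$ and the ten points
$$\gamma(s+kr),\qquad k=1,\dots,10,$$
are $r/2$-separated for every $r<r_0$. Write $e_\#(\Pi|_G)=f_G\mu$. Choose a Lebesgue point $x$ of both $f$ and $f_G$ with $f_G(x)>0$.

For small $r$, sample $(\gamma,s)$ from the normalized restriction of $\Pi$ to $G\cap e^{-1}(B(x,r))$. Let $\Gamma=\gamma([s,s+10r])$, with the ten points above marked.

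**A random curve rarely meets a given curve.** Fix $0<\varepsilon<1$. Constants $K$ below do not depend on $\varepsilon$ or $r$.

Shifting $s$ preserves the measure $\Pi$. Hence, for $0\le a\le11r$, $y\in B(x,12r)$ and $r$ small in terms of $\varepsilon$,
$$\mathbb P\big(\gamma(s+a)\in B(y,2\varepsilon r)\big)\le\frac{\int_{B(y,2\varepsilon r)}f\,d\mu}{\int_{B(x,r)}f_G\,d\mu}\le K\varepsilon^Q .$$
The last inequality uses Ahlfors regularity and the choice of $x$.

If $\Gamma$ meets $B(y,\varepsilon r)$, the event on the left holds for all $a$ in an interval of length $\varepsilon r$. So $\Gamma$ meets any given ball of radius $\varepsilon r$ with probability at most $K\varepsilon^{Q-1}$. A curve of length at most $10r$ is covered by $K/\varepsilon$ such balls. Therefore
$$\mathbb P(\Gamma\text{ meets a given curve of length}\le10r)\le K\varepsilon^{Q-2}.\tag{5.1}$$

**A $K_5$ minor.** Take five independent copies $\Gamma_1,\dots,\Gamma_5$. Partition $B(x,11r)$ into at most $M$ Borel sets of diameter less than $r/100$, with $M$ independent of $r$. Let $\mathcal E$ be the event that, for each $k$, the five $k$-th marked points lie in the same set. By Jensen's inequality, $\mathbb P(\mathcal E)\ge M^{-40}$.

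Assign the ten values of $k$ bijectively to the ten pairs $\{a,b\}\subset\{1,\dots,5\}$. Let $\sigma_{ab}$ be a geodesic between the corresponding marked points of $\Gamma_a$ and $\Gamma_b$, chosen as a Borel function of its endpoints. On $\mathcal E$ these ten geodesics are shorter than $r/100$ and pairwise disjoint.

By independence and (5.1), each of the following events has probability at most $K\varepsilon^{Q-2}$:

- $\Gamma_a$ meets $\Gamma_b$, for given $a\ne b$;
- $\sigma_{ab}$ is shorter than $r/100$ and meets $\Gamma_c$, for given $c\notin\{a,b\}$.

Since $Q>2$, for small $\varepsilon$ there is an outcome in $\mathcal E$ for which none of these events occurs. For small $r$ the whole configuration lies in the planar open set.

We obtain five disjoint paths in $\mathbb R^2$, joined in pairs by ten disjoint paths, each of which avoids the other three of the five. Approximate them by polygonal paths, preserving the attachment points and the disjointness. The result is a finite plane graph with a $K_5$ minor, which is impossible. ∎

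### 5.2. Completion of the proof of Theorem B

Let $X$ be an Ahlfors $Q$-regular PI space of analytic dimension one, homeomorphic to $\mathbb R^n$ with $n\ge2$. Hausdorff dimension is at least topological dimension, so $Q\ge n$.

Suppose $Q=n$, and let $f:X\to\mathbb R^n$ be Lipschitz. For almost every $x$, differentiability places $f(B(x,r))$ within $o(r)$ of a segment of length $O(r)$. Its Lebesgue measure is therefore $o(r^n)=o(\mu(B(x,r)))$. Also $f$ maps $\mu$-null sets to null sets, because $\mu\asymp\mathcal H^n$. By the Vitali covering theorem, $f(X)$ is null.

On the other hand, a homeomorphism $X\to\mathbb R^n$ can be approximated by Lipschitz maps, uniformly on the preimage of the closed unit ball. By degree theory, the image of a sufficiently close approximation contains a ball. This contradiction shows that $Q>n$. Theorem C then excludes $n=2$. ∎
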